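# Multiplier Ideals in Positive and Mixed Characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract**

A multiplier ideal is defined by one inequality for each divisor over a scheme, and the usual proof of its coherence needs a log resolution. We prove coherence, up to an arbitrarily small perturbation, for normal schemes of any dimension over **Z**, over Witt vectors, or over a perfect field of characteristic $p$. The method is to approximate divisors by finite jets in several variables with Witt vector coefficients. It follows that the unperturbed ideals on a regular scheme are coherent for all but countably many exponents, and that log canonical thresholds are lower semicontinuous on regular arithmetic schemes.

## 0. Introduction

Let $\Lambda$ be a perfect field of characteristic $p>0$, or the ring $\mathbf Z$, or a discrete valuation ring of characteristic $0$ with maximal ideal $(p)$ and perfect residue field. Let $X$ be a normal integral scheme of finite type over $\Lambda$, dominating ${\rm Spec}\,\Lambda$, with function field $K$. This covers normal flat schemes over the rings of integers of number fields and $p$-adic fields.

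A *divisor over* $X$ is a prime divisor $E$ on a normal birational model of $X$. Denote its local ring by $\mathcal O_E$ and its valuation by $v_E$. We say that $E$ *passes through* $x\in X$ if $x$ lies in the closure of its center. Let $\Delta$ be an $\mathbf R$-divisor with $K_X+\Delta$ $\mathbf R$-Cartier, and let $A_{X,\Delta}(E)$ be the log discrepancy ([K], Chapter 2). For a nonzero coherent ideal $\mathfrak a$ and $c\ge 0$, put
$$\varphi_c(E)=A_{X,\Delta}(E)-c\,v_E(\mathfrak a).$$

The multiplier ideal $\mathcal J(X,\Delta,\mathfrak a^c)_x$ consists of the $g\in K$ such that $v_E(g)+\varphi_c(E)>0$ for all $E$ through $x$. Its perturbed version $\mathcal J_+(X,\Delta,\mathfrak a^c)_x$ consists of the $g\in K$ such that, for every nonzero $b\in\mathcal O_{X,x}$, there is $\varepsilon>0$ with
$$v_E(g)+\varphi_c(E)\ge \varepsilon\, v_E(b)\qquad\text{for all $E$ through $x$.}$$
We have $\mathcal J_+\subset\mathcal J$. Call $(X,\Delta)$ *strongly klt at* $x$ if $1\in \mathcal J_+(X,\Delta)_x$. A regular scheme with $\Delta=0$ is strongly klt everywhere (Lemma 1.2).

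If a log resolution exists, then $\mathcal J_+=\mathcal J$, and finitely many divisors compute both. This is so in characteristic $0$ by [H], and in dimension at most three by [CP]. Otherwise infinitely many inequalities are involved. It is then not clear that these modules are the stalks of a coherent sheaf, or that the inequalities persist near a point where they hold. The same difficulty affects Lipman's adjoint ideals [L].

In characteristic $p$, Zhu [Z] extended the jet description of log canonical thresholds ([M], [ELM]) to smooth varieties over perfect fields. Canton [C] used Frobenius maps to prove a coherence theorem for valuative multiplier ideals on strongly $F$-regular schemes. In mixed characteristic, localization is known up to perturbation for test ideals ([HLS], [B+]), which are in general smaller than multiplier ideals. To our knowledge, coherence was open for general singularities in characteristic $p$, and even for regular schemes in mixed characteristic. We prove the following.

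**Theorem 0.1.** *The modules $\mathcal J_+(X,\Delta,\mathfrak a^c)_x$ are the stalks of a coherent fractional ideal on $X$. In particular, the strongly klt locus of $(X,\Delta)$ is open.*

For the unperturbed ideals this gives:

**Theorem 0.2.** *Suppose $\Delta$ is effective and $\mathfrak a$ vanishes at every point where $(X,\Delta)$ is not strongly klt. (There is no condition on $\mathfrak a$ if $X$ is regular and $\Delta=0$.) Then $\mathcal J(X,\Delta,\mathfrak a^c)$ equals $\mathcal J_+(X,\Delta,\mathfrak a^c)$, and so is coherent, for all $c\ge0$ outside a well-ordered, hence countable, set.*

Let ${\rm lct}_x(X,\Delta;\mathfrak a)$ be the infimum of $A_{X,\Delta}(E)/v_E(\mathfrak a)$ over the $E$ through $x$ with $v_E(\mathfrak a)>0$.

**Theorem 0.3.** *If $(X,\Delta)$ is strongly klt, then $x\mapsto{\rm lct}_x(X,\Delta;\mathfrak a)$ is lower semicontinuous. In particular, this holds on every regular scheme of finite type over $\mathbf Z$.*

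**Remarks.** We do not prove that $\mathcal J=\mathcal J_+$ in all cases. That would be an analogue of the strong openness theorem [GZ]. Thus Theorem 0.1 settles the coherence problem in its perturbed form, and we do not show that every klt pair is strongly klt.

The proof replaces arcs by jets of maps from a polydisc of the same dimension as $X$, and measures such a map by its Jacobian. This is close in spirit to Eisenman's intrinsic volume [Ei] and to Temkin's Kähler seminorm [T]. Truncating a map and then shrinking the polydisc loses an arbitrarily small amount. The truncations form a scheme of finite type, by Greenberg's use of Witt coordinates [G]. In mixed characteristic, the prime $p$ is treated as one more function on the polydisc. Resolution of singularities is used only in characteristic $0$.

In §1 we express log discrepancies by Jacobians. The main step is Theorem 2.1 in §2, which finds finitely many divisors that account for all divisors violating a given inequality. Theorem 0.1 is deduced in §3, and the other two theorems in §4.

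## 1. Log discrepancies and Jacobians

Let $n$ be the transcendence degree of $K$ over ${\rm Frac}\,\Lambda$. For a nonzero $\omega\in\Omega^n_{K/\Lambda}$, put $A_\omega(E)=1+{\rm ord}_E\,\omega$, the order being taken in the dualizing module of $\mathcal O_E$ over $\Lambda$.

Fix a residue characteristic $p>0$, and let $k$ be the residue field of $\Lambda$ at $p$. Put $d=n$ if $\Lambda=k$ (equal characteristic), and $d=n+1$ otherwise (mixed characteristic). If $E$ has residue characteristic $p$, its residue field is finitely generated over $k$, of transcendence degree $d-1$.

Choose a uniformizer $y_1$ of $\mathcal O_E$, and lifts $y_2,\dots,y_d$ of a separating transcendence basis. Then $\mathcal O_E$ is unramified over $\Lambda[y_1,\dots,y_d]$. So it is a quotient of an essentially étale local $\Lambda[y]$-algebra $Q$ ([EGA], 18.4.7). In equal characteristic $Q=\mathcal O_E$. In mixed characteristic
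$$\mathcal O_E=Q/(G),\qquad G=p-y_1^{\,e}q,\qquad e=v_E(p),\quad q\in Q.$$
By adjunction, for $g_1,\dots,g_n\in Q$,
$${\rm ord}_E(dg_1\wedge\cdots\wedge dg_n)=v_E\left(\frac{\partial(g_1,\dots,g_n,G)}{\partial(y_1,\dots,y_d)}\right),\tag{1}$$
with $G$ omitted in equal characteristic.

Thus wedge products of differentials of elements of $\mathcal O_E$ have $A\ge1$. Writing each nonzero $g_i\in K$ as a unit times a power of $y_1$, we get
$$A_\eta(E)\ge0\qquad\text{for }\eta=d\log g_1\wedge\cdots\wedge d\log g_n.\tag{2}$$
Both facts also hold in residue characteristic $0$, where $\mathcal O_E$ is essentially smooth.

For a $k$-algebra $B$, write $W(B)$ and $W_M(B)$ for the rings of Witt vectors, and $[t]$ for Teichmüller lifts. In equal characteristic, both rings are to be read as $B$, and $[t]=t$. They are $\Lambda$-algebras.

Suppose a ring carries derivations $\partial/\partial s_1,\dots,\partial/\partial s_d$ and a distinguished element $\xi$. We write
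$$\{g_1,\dots,g_n\}=\frac{\partial(g_1,\dots,g_n,\xi)}{\partial(s_1,\dots,s_d)}.$$
In equal characteristic, $\xi$ is always $0$ and is omitted from the determinant. Modulo $\xi$, the bracket depends only on the $g_i$ modulo $\xi$.

Let $\kappa\supset k$ be a perfect field. Let $\mathcal T$ be the completed local ring of $W(\kappa)[[\pi]][s_1,\dots,s_d]$ at $(p,\pi)$. The derivations $\partial/\partial s_i$ extend to $\mathcal T$ and kill $\pi$. Let $\xi\in\mathcal T$ satisfy $\xi\equiv p\pmod\pi$. Then $V=\mathcal T/(\xi)$ is a complete discrete valuation ring with uniformizer $\pi$. Denote its valuation by $v$.

**Lemma 1.1.** *Let $X={\rm Spec}\,R$, with $R$ generated over $\Lambda$ by $X_1,\dots,X_m$, and let $\omega=\sum_I h_I\,dX_I$ with $h_I\in R$. Let $\iota:R\to V$ be a $\Lambda$-homomorphism whose image contains a nonzero nonunit. Choose lifts $u_i\in\mathcal T$ of $\iota(X_i)$, and suppose that*
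$$J=\sum_I\iota(h_I)\{u_I\}\in V$$
*is nonzero. Then $\iota$ is injective, and $v|_K=\lambda v_E$ for a divisor $E$ over $X$ and an integer $\lambda\geq1$. Moreover $\lambda A_\omega(E)\le v(J)$.*

**Proof.** Let $\mathcal O$ be the intersection of $V$ with the fraction field of $\iota(R)$. It is a discrete valuation ring. By Abhyankar's inequality, its residue field $\kappa_0$ has transcendence degree at most $d-1$ over $k$, and equality forces $\iota$ to be injective.

Let $y_1$ be a uniformizer of $\mathcal O$, and put $\lambda=v(y_1)$. Let $y_2,\dots,y_l$ lift a $p$-basis of $\kappa_0$, so that $l-1\le{\rm trdeg}_k\,\kappa_0$. Choose lifts $\tilde y_i\in\mathcal T$, with $\tilde y_1\in\pi^\lambda\mathcal T$. We claim that $l\ge d$.

Fix $L\ge1$. Modulo $y_1^L$, every element of $\mathcal O$ is a polynomial in $y_1,\dots,y_l$ whose coefficients are $p^L$-th powers. So any $g\in\mathcal T$ with image in $\mathcal O$ has the form
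$$g=P+\xi g'+\pi^Lg'',$$
where $P$ is a polynomial in the $\tilde y_i$ and in $p^L$-th powers. Take gradients with respect to $s$, with values in $(V/\pi^L)^d$. Let $D$ be the span of $\nabla\tilde y_1,\dots,\nabla\tilde y_l$. Since $p^L=0$ in $V/\pi^L$, we have $\nabla P\in D$. Hence $\nabla g\in D+V\nabla\xi$.

In mixed characteristic, apply this to a lift of $p/y_1$. We obtain an equation $p-\tilde y_1P=\xi g'+\pi^Lg''$. Reducing modulo $\pi$ shows that $g'$ is a unit, so $\nabla\xi\in D$.

In either case, all $d$ rows of each bracket $\{u_I\}$ lie in $D$. If $l<d$, then $J\equiv0\pmod{\pi^L}$ for every $L$, which is absurd. This proves the claim.

So $\iota$ is injective and ${\rm trdeg}_k\,\kappa_0=d-1$. Adjoin lifts of a transcendence basis to $R$ and normalize. By the dimension formula, the center of $\mathcal O$ on this model has codimension one. Thus $\mathcal O=\mathcal O_E$ for a divisor $E$ over $X$.

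Now take $y_1,\dots,y_d$ and $Q$ as in (1), with lifts $\tilde y_i$ as above. Since $Q$ is essentially étale, the map $Q\to V$ lifts to $Q\to\mathcal T$ with $y_i\mapsto\tilde y_i$. In mixed characteristic, the image of $G$ is divisible by $\xi$ and congruent to $p$ modulo $\pi$, so it is a unit times $\xi$. The chain rule and (1) give
$$v(J)=\lambda\,{\rm ord}_E\,\omega+v\left(\frac{\partial(\tilde y_1,\dots,\tilde y_d)}{\partial(s_1,\dots,s_d)}\right).$$
The last term is at least $\lambda$, because $\nabla\tilde y_1$ is divisible by $\pi^\lambda$. ∎

The next estimate is well known.

**Lemma 1.2.** *Suppose $\mathcal O_{X,x}$ is regular, and let $b\ne0$ have order $\mu$ in it. Then $v_E(b)\le\mu A_X(E)$ for all $E$ through $x$.*

**Proof.** Let $R_0$ be the local ring at the center of $E$. The order $\mu_0$ of $b$ in $R_0$ is at most $\mu$ ([N], 38.3). If $\dim R_0=1$, there is nothing to prove.

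Otherwise blow up the closed point of ${\rm Spec}\,R_0$. Let $R_1$ be the local ring at the new center, and let $y$ define the exceptional divisor there. Then $b=y^{\mu_0}b_1$, where $b_1$ has order at most $\mu_0$ in $R_1$. Also
$$A_{R_0}(E)=A_{R_1}(E)+(\dim R_0-1)\,v_E(y).$$
The result follows by induction on the positive integer $A_{R_0}(E)$. ∎

## 2. A finiteness theorem

In this section $X={\rm Spec}\,R$, with $R=\Lambda[X_1,\dots,X_m]/(F_1,F_2,\dots)$. We fix the following data:

- a nonzero $z\in R$ such that $R[1/z]$ is smooth over $\Lambda$;
- a form $\omega=\sum h_I\,dX_I$, with $h_I\in R$, that generates $\Omega^n_{R[1/z]/\Lambda}$;
- finitely many elements $f_1=z,f_2,\dots$ of $R$, each dividing $z$;
- finitely many ideals $\mathfrak a_i$, each generated by some of the $f_j$, and real numbers $r_i$.

We choose polynomials representing $h_I$ and $f_j$. Put
$$\varphi(E)=A_\omega(E)+\sum_i r_i\,v_E(\mathfrak a_i),\qquad C=\sum_i|r_i|.$$
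Then
$$A_\omega(E)\ge1,\qquad|\varphi(E)-A_\omega(E)|\le C\,v_E(z).\tag{3}$$

**Theorem 2.1.** *Let $\varepsilon>0$. There are $\delta>0$ and finitely many divisors $E_1,\dots,E_l$ over $X$, with centers $\mathfrak p_1,\dots,\mathfrak p_l$, such that:*

*(a) $\varphi(E_i)\le2\varepsilon\,v_{E_i}(z)$ for each $i$.*

*(b) If $\varphi(E)\le\varepsilon\,v_E(z)$, then $v_E(\mathfrak p_i)\ge\delta\,v_E(z)$ for some $i$.*

Call $E$ *bad* if $\varphi(E)\le\varepsilon v_E(z)$. By (3), a bad divisor has $v_E(z)>0$. We divide the bad divisors into finitely many classes, and find $\delta$ and the $E_i$ for each class separately. The first class consists of the divisors that are nearly of characteristic $0$.

**Lemma 2.2.** *Suppose $\Lambda$ has characteristic $0$. There are an integer $\nu\ge1$ and $\theta>0$ such that Theorem 2.1 holds for the bad divisors with $v_E(\nu)\le\theta\,v_E(z)$.*

**Proof.** By [H], there is a blowup $Y\to X$ with the following properties on the generic fiber. It is smooth, it is an isomorphism where $z\ne0$, the $\mathfrak a_i$ are invertible, and the components $D_\alpha$ of $z=0$ have simple normal crossings. Blow up the ideals of the closures of the $D_\alpha$ as well. This does not change the generic fiber.

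Cover $Y$ by finitely many affine opens ${\rm Spec}\,R'$ on which these ideals have generators $y_\alpha$. Put $m_\alpha=v_{D_\alpha}(z)$. Over $R'\otimes\mathbf Q$, the ideals $(z)$ and $\mathfrak a_i$ are generated by monomials in the $y_\alpha$. The form $\omega/\prod y_\alpha^{A_\omega(D_\alpha)}$ has logarithmic poles. So it is a combination of wedge products of forms $d\log y_\alpha$ and $dg$, with $g\in R'$.

Let $\nu$ clear the denominators in these finitely many relations. For $E$ centered in ${\rm Spec}\,R'$, put $w_\alpha=v_E(y_\alpha)\ge0$. Using (2), we get
$$\varphi(E)\ge\sum\varphi(D_\alpha)w_\alpha-(C+1)v_E(\nu),\qquad v_E(z)\le\sum m_\alpha w_\alpha+v_E(\nu).$$
Take $\theta=\varepsilon/(2C+2+4\varepsilon)$. If $E$ is bad and $v_E(\nu)\le\theta v_E(z)$, then
$$\sum_\alpha\bigl(\varphi(D_\alpha)-2\varepsilon m_\alpha\bigr)w_\alpha\le-\frac\varepsilon2\,v_E(z).$$
Hence some $\alpha$ has $\varphi(D_\alpha)<2\varepsilon m_\alpha$ and $w_\alpha\ge\delta v_E(z)$, for a constant $\delta>0$.

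The center $\mathfrak p_\alpha$ of $D_\alpha$ satisfies $\mathfrak p_\alpha R'\subset y_\alpha R'$. So $v_E(\mathfrak p_\alpha)\ge w_\alpha$. We take for the $E_i$ the $D_\alpha$ with $\varphi(D_\alpha)<2\varepsilon m_\alpha$. ∎

Each remaining bad divisor has residue characteristic one of finitely many primes. Fix such a prime $p$. Choose a power $N$ of $p$ so large that
$$\varepsilon N\ge d+1+2C,$$
and that $v_E(p)\ge v_E(z)/N$ for all remaining bad divisors of residue characteristic $p$. The second condition is vacuous in equal characteristic. For such a divisor $E$, put
$$\tau=v_E(z)/N,\qquad n_0=\lceil A_\omega(E)/\tau\rceil,\qquad n_j=\lfloor v_E(f_j)/\tau\rfloor\quad(j\ge1).$$
Call $(n_0,n_1,\dots)$ the *type* of $E$. We have $n_1=N$ and $0\le n_j\le N$ for $j\geq 1$. By (3), $0<n_0\le(\varepsilon+C)N+1$. So only finitely many types occur, and we fix one that does.

We use Elkik's form of Hensel's lemma ([E], Lemme 1). Since $R[1/z]$ is smooth, her Jacobian ideal contains a power of $z$ modulo the $F_i$. So there is an integer $a$ with the following property.

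> Let $V$ be a complete discrete valuation ring over $\Lambda$, and let $u\in V^m$ be such that $z(u)$ is a nonzero nonunit. Suppose $M_1>2a$ and all $F_i(u)\equiv0\pmod{z(u)^{M_1}}$. Then the $F_i$ have a common zero congruent to $u$ modulo $z(u)^{M_1-a}$.

Choose $M_1>2a$ with $N(M_1-a)\ge n_0+d+N+2$, and put $M=(N+1)M_1$.

We now define a scheme of jets. For a $k$-algebra $B$, consider an element $t\in B$ and polynomials $u_1,\dots,u_m,w,\alpha_j,\beta_j,\gamma$ of degree at most $M$ in $W_M(B)[s_1,\dots,s_d]$. In equal characteristic we require $w=0$. Put
$$T=[t],\qquad\xi=p-Tw,\qquad J(u)=\sum_Ih_I(u)\{u_I\}.$$
Impose the following congruences modulo $(\xi)+(s_1,\dots,s_d)^M$:
$$F_i(u)\equiv0,\qquad f_j(u)\equiv T^{n_j}\alpha_j,\qquad f_j(u)\beta_j\equiv T^{n_j+1},\qquad J(u)\gamma\equiv T^{n_0}.\tag{4}$$
For each congruence, include the multiplier of $\xi$ as a further unknown polynomial of degree at most $M$. In Witt coordinates, (4) is then a finite system of polynomial equations over $k$. Let $\mathcal A$ be its coordinate ring modulo $t$-power torsion. This is a finitely generated $k$-algebra in which $t$ is not a zero divisor.

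Setting $s=0$, taking the zeroth Witt component and reducing modulo $t$ kills $\xi$. So $X_i\mapsto u_i$ induces a homomorphism
$$\rho:R\to\mathcal A/t\mathcal A.$$

For a perfect field $\kappa\supset k$, put $O_\kappa=\bigcup_i\kappa[[\pi^{1/p^i}]]$. We have
$$W_M(O_\kappa)=\bigcup_iW_M(\kappa)[[\pi^{1/p^i}]],\tag{5}$$
with the powers of $\pi$ being Teichmüller lifts. Indeed, in mixed characteristic the right side is a flat $\mathbf Z/p^M$-algebra whose reduction is the perfect ring $O_\kappa$ (compare [S], II §5).

**Lemma 2.3.** *If $E$ has the fixed type, then $v_E(g)\ge v_E(z)/N$ for all $g\in\ker\rho$.*

**Proof.** Let $\kappa$ be the perfect closure of the residue field of $E$, and take $Q$ as in §1. There is a local homomorphism $Q\to W(\kappa)[[\pi]][[s]]$ with
$$y_1\mapsto\pi(1+s_1),\qquad y_i\mapsto[\bar y_i]+s_i\quad(i\ge2).$$
Let $u_i$ be the image of a lift of $X_i$ to $Q$. In mixed characteristic, let $\xi$ be the image of $G$.

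Modulo $\xi$, the target is an $\mathcal O_E$-algebra in which each nonzero $g\in\mathcal O_E$ is a unit times $\pi^{v_E(g)}$. The Jacobian of $y$ with respect to $s$ is $\pi$. So by (1), $J(u)$ is a unit times $\pi^{A_\omega(E)}$ modulo $\xi$.

Adjoin $\pi^{1/N}$ and put $T=\pi^\tau$. Since $v_E(p)\ge\tau$, we can write $\xi=p-Tw$. By the definition of the type, the congruences (4) have solutions in power series, modulo $\xi$ alone. Truncate these at degree $M$ and use (5). We obtain a homomorphism $\mathcal A\to O_\kappa$ with $t\mapsto\pi^\tau$.

The composite $R\to\mathcal A/t\mathcal A\to O_\kappa/\pi^\tau$ sends a nonzero $g$ to a unit times $\pi^{v_E(g)}$. This vanishes only if $v_E(g)\ge\tau$. ∎

**Lemma 2.4.** *Let $\mathfrak q$ be a minimal prime of $\mathcal A/t\mathcal A$. There is a divisor $E'$ over $X$, with center $\rho^{-1}(\mathfrak q)$, such that $\varphi(E')\le2\varepsilon\,v_{E'}(z)$.*

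**Proof.** Regard $\mathfrak q$ as a prime of $\mathcal A$. It has height one, and $t$ lies in no minimal prime of $\mathcal A$. Normalize a component through $\mathfrak q$, complete, and extend the residue field. This gives a $k$-homomorphism $\mathcal A\to\kappa[[\pi]]$, with $\kappa$ perfect, such that $t$ has nonzero image and $\mathfrak q$ is the inverse image of $(\pi)$. It defines a solution of (4).

By (5), after replacing $\pi$ by a $p$-power root, all coefficients of this solution lie in $W_M(\kappa)[[\pi]]$. Moreover $T$ is a unit times a positive power of $\pi$. Lift everything to $W(\kappa)[[\pi]]$, keeping this form for $T$.

Now shrink the polydisc, by putting
$$u'(s)=u(Ts),\qquad\xi'=p-T\,w(Ts),\qquad V=\mathcal T/(\xi').$$
Put $\tau'=v(T)>0$. In $V$, the element $p$ is divisible by $T$. So after the substitution $s\mapsto Ts$, the congruences (4) hold in $V$ modulo $T^M$. The brackets formed with $u'$ and $\xi'$ acquire a factor $T^d$. Since $M$ exceeds both $n_0$ and $N+1$, we obtain $v(F_i(u'))\ge M\tau'$ and
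$$n_j\tau'\le v(f_j(u'))\le(n_j+1)\tau',\qquad v(J(u'))\le(n_0+d)\tau'.\tag{6}$$

In particular $N\tau'\le v(z(u'))\le(N+1)\tau'$. By Elkik's lemma, there is $u''\in\mathcal T^m$ with
$$u''\equiv u'\pmod{T^{\,n_0+d+N+2}}$$
whose image in $V^m$ is a common zero of the $F_i$. The derivations $\partial/\partial s_i$ kill $T$, so (6) also holds for $u''$.

Apply Lemma 1.1 to the resulting map $R\to V$. We get a divisor $E'$ with $v|_K=\lambda v_{E'}$. Modulo $(p,\pi)$ we have $u''\equiv u(0)$, so the center of $E'$ is $\rho^{-1}(\mathfrak q)$.

It remains to estimate $\varphi(E')$. Let $\sigma=n_0+\sum_ir_i\min_j n_j$, where the $i$-th minimum runs over the chosen generators $f_j$ of $\mathfrak a_i$. For a bad divisor $E$ of the fixed type,
$$\sigma-1-C\le\varphi(E)/\tau\le\varepsilon N.$$
By (6) and Lemma 1.1,
$$\lambda\varphi(E')/\tau'\le\sigma+d+C\le\varepsilon N+d+1+2C\le2\varepsilon N.$$
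Since $\lambda v_{E'}(z)\ge N\tau'$, the lemma follows. ∎

**Proof of Theorem 2.1.** By Lemma 2.2, it is enough to treat the bad divisors of one type. The ring $\mathcal A/t\mathcal A$ is nonzero by Lemma 2.3. Let $\mathfrak q_1,\dots,\mathfrak q_l$ be its minimal primes. Lemma 2.4 supplies divisors $E_i$ satisfying (a), with centers $\mathfrak p_i=\rho^{-1}(\mathfrak q_i)$.

For some $\mu\geq1$ we have $(\mathfrak p_1\cdots\mathfrak p_l)^\mu\subset\ker\rho$. By Lemma 2.3, every $E$ of the given type satisfies
$$\mu\sum_i v_E(\mathfrak p_i)\ge v_E(z)/N.$$
This gives (b) with $\delta=1/(\mu lN)$. ∎

## 3. Coherence of the perturbed ideals

The notation of §2 remains in force in the next two lemmas.

**Lemma 3.1.** *Let $\mathfrak p\in X$ and $\varepsilon>0$. Suppose $\varphi(E)\ge3\varepsilon\,v_E(z)$ for all $E$ through $\mathfrak p$. Then there is $u\in R\setminus\mathfrak p$ such that*
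$$\varphi(E)+v_E(u)\ge\varepsilon\,v_E(z)\qquad\text{for all $E$ over $X$.}$$

**Proof.** Take $E_i$, $\mathfrak p_i$ and $\delta$ from Theorem 2.1. By (a) and (3), $v_{E_i}(z)>0$. So no $E_i$ passes through $\mathfrak p$, and we can choose $u_0\in\bigcap\mathfrak p_i$ outside $\mathfrak p$.

Every bad $E$ has $v_E(u_0)\ge\delta v_E(z)$ and $\varphi(E)\ge-Cv_E(z)$. Take $u=u_0^j$ with $j\delta\ge C+\varepsilon$. The other divisors satisfy the inequality already. ∎

**Lemma 3.2.** *For each nonzero $b\in R$ there is a constant $C_b$ such that*
$$v_E(b)\le C_b\bigl(A_\omega(E)+v_E(z)\bigr)\qquad\text{for all $E$ over $X$.}$$

**Proof.** If $z\notin\mathfrak p$, then $R_{\mathfrak p}$ is regular, and $A_\omega=A_X$ on the divisors through $\mathfrak p$. By Lemma 1.2, we may apply Lemma 3.1 with $\varphi=A_\omega$ and with $zb$ in place of $z$. This gives $u_{\mathfrak p}\notin\mathfrak p$ and $\varepsilon_{\mathfrak p}>0$ with
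$$A_\omega(E)+v_E(u_{\mathfrak p})\ge\varepsilon_{\mathfrak p}\,v_E(b)\qquad\text{for all }E.$$
Finitely many of the $u_{\mathfrak p}$ generate an ideal containing some power $z^j$. For each $E$, one of them has $v_E(u_{\mathfrak p})\le j\,v_E(z)$. ∎

**Proof of Theorem 0.1.** We may assume that $X={\rm Spec}\,R$, and that $K_X+\Delta$ is a real combination of principal divisors.

Let $\mathcal M$ be the set of $g\in K$ with the following property: for each nonzero $b\in R$ there is $\varepsilon>0$ such that $v_E(g)+\varphi_c(E)\ge\varepsilon v_E(b)$ for all $E$ over $X$. This is an $R$-module.

Its elements satisfy $v_E(g)>-\varphi_c(E)$ for every prime divisor $E$ on $X$, and $\varphi_c(E)=1$ for all but finitely many of these. Since $R$ is normal, $\mathcal M$ is finitely generated. Clearly $\mathcal M_{\mathfrak p}\subset\mathcal J_+(X,\Delta,\mathfrak a^c)_{\mathfrak p}$ for every $\mathfrak p$. We prove the reverse inclusion.

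Let $g\neq0$ lie in $\mathcal J_+(X,\Delta,\mathfrak a^c)_{\mathfrak p}$, and put $\varphi(E)=v_E(g)+\varphi_c(E)$. This function has the form considered in §2. To see this, take any nonzero $\omega$, and write ${\rm div}\,\omega+\Delta=\sum r_i\,{\rm div}\,g_i$. Then
$$A_{X,\Delta}(E)=A_\omega(E)-\sum r_i\,v_E(g_i).$$
Choose $z$ divisible by the numerators and denominators of $g$ and the $g_i$, and by a set of nonzero generators of $\mathfrak a$. Arrange also that $R[1/z]$ is smooth, with $\omega$ as a generator of its top forms. Finally multiply $\omega$ by a power of $z$, adjusting the coefficient of $v_E(z)$.

The definition of $\mathcal J_+$, with $b=z$, is the hypothesis of Lemma 3.1. So there are $u\in R\setminus\mathfrak p$ and $\varepsilon>0$ such that $\psi(E)=\varphi(E)+v_E(u)$ satisfies $\psi(E)\ge\varepsilon v_E(z)$ for all $E$. By (3), also $\psi(E)\ge A_\omega(E)-Cv_E(z)$. Hence
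$$A_\omega(E)+v_E(z)\le\Bigl(1+\frac{C+1}{\varepsilon}\Bigr)\psi(E).$$
Lemma 3.2 now shows that $ug\in\mathcal M$. Thus $g\in\mathcal M_{\mathfrak p}$, which proves coherence.

The strongly klt locus is the complement of the support of the coherent sheaf $\mathcal O_X/(\mathcal O_X\cap\mathcal J_+(X,\Delta))$. So it is open. ∎

## 4. Unperturbed ideals and thresholds

Write $\mathcal J(c)$ and $\mathcal J_+(c)$ for the two ideals attached to $(X,\Delta,\mathfrak a^c)$.

**Lemma 4.1.** *For each $c\ge0$ there is $\eta>0$ such that $\mathcal J_+(c')=\mathcal J_+(c)$ for $c<c'<c+\eta$.*

**Proof.** Let $g\in\mathcal J_+(c)_x$. Taking $b\in\mathfrak a_x$, we find $\varepsilon>0$ with $v_E(g)+\varphi_c(E)\ge2\varepsilon v_E(\mathfrak a)$ for all $E$ through $x$. Then
$$v_E(g)+\varphi_{c+\varepsilon}(E)\ge\tfrac12\bigl(v_E(g)+\varphi_c(E)\bigr),$$
so $g\in\mathcal J_+(c+\varepsilon)_x$. Thus $\mathcal J_+(c)$ is the increasing union of the $\mathcal J_+(c')$ as $c'$ decreases to $c$. These sheaves are coherent by Theorem 0.1, so the union stabilizes. ∎

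**Proof of Theorem 0.2.** We first show that $\mathcal J(c')_x\subset\mathcal J_+(c)_x$ for $c'>c$. By Theorem 0.1 and the hypothesis on $\mathfrak a$, some power $\mathfrak a^j$ lies in $\mathcal J_+(X,\Delta)$. So for each nonzero $b\in\mathcal O_{X,x}$ there is $\varepsilon>0$ with
$$A_{X,\Delta}(E)+j\,v_E(\mathfrak a)\ge\varepsilon\,v_E(b)\qquad\text{for all $E$ through $x$.}$$

Let $g\in\mathcal J(c')_x$. Since $\Delta$ is effective, $g\in\mathcal O_{X,x}$. Put $\psi(E)=v_E(g)+\varphi_c(E)$. Then
$$\psi(E)\ge(c'-c)\,v_E(\mathfrak a),\qquad\psi(E)+(c+j)\,v_E(\mathfrak a)\ge\varepsilon\,v_E(b).$$
These two inequalities give $g\in\mathcal J_+(c)_x$.

We therefore have $\mathcal J_+(c')\subset\mathcal J(c')\subset\mathcal J_+(c)$. By Lemma 4.1, all three agree for $c<c'<c+\eta$. So the set of exponents where $\mathcal J\ne\mathcal J_+$ contains no strictly decreasing sequence. It is thus well-ordered. ∎

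**Proof of Theorem 0.3.** Suppose ${\rm lct}_x(X,\Delta;\mathfrak a)>c\ge0$, and choose $c<c'<c''<{\rm lct}_x(X,\Delta;\mathfrak a)$. For all $E$ through $x$,
$$\varphi_{c'}(E)\ge(1-c'/c'')\,A_{X,\Delta}(E).$$
Since $(X,\Delta)$ is strongly klt, this gives $1\in\mathcal J_+(c')_x$. By Theorem 0.1, the same holds at every point $y$ of a neighborhood of $x$. There we have ${\rm lct}_y(X,\Delta;\mathfrak a)\ge c'>c$. The last assertion follows from Lemma 1.2. ∎
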